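\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\hS}{\widehat{S}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\diag}{\operatorname{diag}}

\title{The Undecidability of Absolute Profinite Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether a finitely presented residually finite group is profinitely rigid in the absolute sense, even when the group is solvable of derived length three. Among finitely generated groups, the profinitely rigid ones form a complete coanalytic set, so they admit no Borel characterisation. There are $2^{\aleph_0}$ of them, with word problems of every Turing degree. These results rest on an exact computation of the profinite genus for a family of quotients of triangular matrix groups.
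\end{abstract}
\maketitle

\section{Introduction}

The \emph{genus} of a finitely generated residually finite group $\Gamma$ is the set of isomorphism classes of finitely generated residually finite groups $\Delta$ with the same finite quotients as $\Gamma$, or equivalently with $\wh\Delta\cong\hG$. When the genus has a single element, $\Gamma$ is \emph{profinitely rigid in the absolute sense}. We shall simply say \emph{profinitely rigid}.

The basic problem of the subject is to determine which groups are profinitely rigid. Examples include certain arithmetic Kleinian groups \cite{BMRS}, solvable Baumslag--Solitar groups \cite{WykA}, free metabelian groups \cite{WykB} and the lamplighter groups $\mathbb F_p^n\wr\Z$ \cite{Bla}. Nikolov and Wykowski \cite{NW} added the groups $\Z^n\wr\Z$. As they point out, what makes the general problem hard is that one must rule out every possible $\Delta$, with no prior knowledge of its structure. In this article we prove that this difficulty cannot be removed: the problem has no algorithmic solution for finitely presented groups, and no Borel solution for finitely generated groups.

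\begin{theoremA}\label{Thm::A}
There is a recursive sequence of finite presentations of residually finite solvable groups $\Gamma_n$ of derived length three such that the set
\[
\{n\in\N : \Gamma_n \text{ is profinitely rigid}\}
\]
is $\Pi^0_2$-complete. In particular, neither this set nor its complement is recursively enumerable. Whenever $\Gamma_n$ is not profinitely rigid, its genus contains a finitely presented group not isomorphic to $\Gamma_n$.
\end{theoremA}

Bridson \cite{Bri} showed that isomorphism is undecidable for pairs of finitely presented residually finite groups with the same profinite completion, and Bridson and Wilton \cite{BW} showed that isomorphism of the completions is undecidable. These results compare two given groups, whereas Theorem~\ref{Thm::A} requires control of an entire genus. Nor can one arrange, in the manner of Adian and Rabin, that all positive instances are isomorphic to one known rigid group. Indeed, a finitely presented rigid group can be recognised among finitely presented residually finite groups, by searching in parallel for an isomorphism and for a distinguishing finite quotient.

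For finitely generated groups, complexity is measured in the space of marked groups. The definition of rigidity has one universal quantifier over that space, so it describes a coanalytic set. Our second theorem says that this quantifier cannot be eliminated. A \emph{tree} is a set of finite sequences of natural numbers that is closed under taking initial segments.

\begin{theoremA}\label{Thm::B}
There is a finitely presented solvable group $E$ of derived length three and a continuous map $\cT\mapsto\Gamma_\cT$ from trees to residually finite marked quotients of $E$ with the following properties.
\begin{enumerate}
\item If $\cT$ has no infinite branch, then $\Gamma_\cT$ is profinitely rigid.
\item If $\cT$ has an infinite branch, then the genus of $\Gamma_\cT$ has cardinality $2^{\aleph_0}$.
\end{enumerate}
Consequently, the profinitely rigid groups form a complete coanalytic, and hence non-Borel, subset of the space of finitely generated marked groups.
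\end{theoremA}

\begin{corollaryA}\label{Cor::C}
\leavevmode
\begin{enumerate}
\item Every Turing degree contains the word problem of a profinitely rigid group. In particular, there are $2^{\aleph_0}$ pairwise non-isomorphic profinitely rigid groups.
\item There is a group with solvable word problem whose genus has cardinality $2^{\aleph_0}$ and contains no other recursively presented group.
\end{enumerate}
\end{corollaryA}

To our knowledge, only countably many profinitely rigid groups were previously known. The derived length in Theorem~\ref{Thm::B} is optimal, since there are only countably many finitely generated metabelian groups \cite{Hal54}. Solvable groups with uncountable genus were constructed by Nikolov and Segal \cite{NS}, and other non-Borel classes of groups were found by Wesolek and Williams \cite{WW}. Corollary~\ref{Cor::C}(2) should be compared with the groups of Bridson, Reid and Spitler \cite{BRS}, which are rigid among finitely presented groups but not among finitely generated ones. We do not determine whether rigidity of finitely presented groups is harder than $\Pi^0_2$.

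Our strategy begins as in \cite{NW,WykA}: inside an arbitrary $\Delta$ in the genus, we locate counterparts of the modules from which $\Gamma$ is built. That locally isomorphic modules give groups in the same genus goes back to Pickel \cite{Pic}. Our groups are quotients of variants of Abels' group \cite{Abe} over Baumslag's ring \cite{Bau}. Computations were first encoded in finitely presented solvable groups by Kharlampovich \cite{Kha}, and in residually finite ones in \cite{KMS}. Our encoding is different, in that it divides the instructions of a program between two subspaces of a module. The relations of the group involve these subspaces only separately, while its genus depends on their sum.

Section~\ref{Sec::Prelims} collects the commutative algebra and the quoted results that we need. In Section~\ref{Sec::Groups} we attach a group to each module with finitely many distinguished subspaces, and in Section~\ref{Sec::Genus} we compute its genus. Theorem~\ref{Thm::A} is deduced in Section~\ref{Sec::A}, and Theorem~\ref{Thm::B} and Corollary~\ref{Cor::C} in Section~\ref{Sec::B}.

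\section{Preliminary Results}\label{Sec::Prelims}

Throughout, $k=\mathbb F_3$, $\N=\{0,1,2,\dots\}$ and $[g,h]=ghg^{-1}h^{-1}$. A bar denotes closure in the ambient profinite completion.

\subsection{Completions of Modules}
Let $A$ be a finitely generated commutative $k$-algebra and $M$ a finitely generated $A$-module. We give $M$ the topology defined by its finite-index submodules, and write $\wh M$ for the completion. Every maximal ideal of $A$ has finite index, so $\wh A$ is the product of the completed local rings of $A$ at its maximal ideals. Hence $\wh A$ is faithfully flat over $A$, and $\wh M=\wh A\otimes_AM$. We use the following consequences freely. Completion is exact, $M$ embeds in $\wh M$, submodules of $M$ are closed, and $A\cap\wh A^\times=A^\times$. An element $s\in\wh A$ lies in $A$ if $s\otimes1=1\otimes s$ in $\wh A\otimes_A\wh A$.

A \emph{form} of $M$ is a finitely generated $A$-submodule $M'\leq\wh M$ whose inclusion induces an isomorphism $\wh{M'}\to\wh M$. A form of $A$ is projective of rank one, by faithful flatness. If $A$ is a unique factorisation domain, the forms of $A$ are therefore the modules $bA$ with $b\in\wh A^\times$.

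The closure of a $k$-subspace of $M$ is the common kernel of the continuous linear functionals that vanish on it. If $\phi\colon M\to k$ is continuous, then for all $c\in A$ and $x\in M$ the sequence $\phi(c^nx)$ is eventually periodic.

\subsection{Baumslag's Ring}
Fix $d\geq1$ and put
\[
S=k[a_i^{\pm1},(1+a_i)^{-1}:1\leq i\leq d],\qquad T=\langle a_i,1+a_i:1\leq i\leq d\rangle\cong\Z^{2d}.
\]
Then $S$ is a unique factorisation domain spanned by $T$, and $S^\times=\{\pm1\}\times T$. For $J\subseteq\{1,\dots,d\}$, define $S_J$ and $T_J$ in the same way using only the variables $a_i$ with $i\in J$. Setting the other variables equal to $1$ gives a retraction $\epsilon_J\colon S\to S_J$. It extends to completions, so $\hS_J$ is the closure of $S_J$ in $\hS$, and $\hS_J\cap S=S_J$.

Put $c_i=a_i+a_i^{-1}+(1+a_i)^{-1}$. Then $a_i$ has minimal polynomial
\[
z^3+(1-c_i)z^2+(2-c_i)z+1
\]
over $k(c_i)$. This polynomial takes the values $1$ and $-1$ at $z=0$ and $z=-1$, so $a_i$ and $1+a_i$ are invertible in $k[c_i,a_i]$. Consequently
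\begin{equation}\label{Eq::Free}
S=F\otimes_kk[c_1,\dots,c_d],\qquad F=\operatorname{span}_k\{a_1^{n_1}\cdots a_d^{n_d}:0\leq n_i\leq2\}.
\end{equation}

\begin{lemma}\label{Lem::Scalar}
If $b\in\hS^\times$ and $bS\cap\hS_J$ is dense in $\hS_J$, then $b\in\hS_J^\times S^\times$.
\end{lemma}
\begin{proof}
After dividing $b$ by $\epsilon_J(b)$, we may assume that $\epsilon_J(b)=1$. If $s\in S$ and $bs\in\hS_J$, then $bs=\epsilon_J(bs)=\epsilon_J(s)\in S_J$. Thus $bS\cap\hS_J$ is a dense ideal of $S_J$, and so contains $1$. Hence $b^{-1}\in S\cap\hS^\times=S^\times$.
\end{proof}

The next lemma is a case of Chevalley's theorem on units. It lets us regard $\wh T$ as a subgroup of $\hS^\times$, with $\wh T\cap S^\times=T$.

\begin{lemma}\label{Lem::Units}
The natural map $\{\pm1\}\times\wh T\to\hS^\times$ is injective.
\end{lemma}
\begin{proof}
Using the retractions $\epsilon_{\{i\}}$, we may assume that $d=1$. Suppose that $a^\mu(1+a)^\nu=\pm1$ with $\mu,\nu\in\wh\Z$. Logarithmic differentiation gives $\mu/a+\nu/(1+a)=0$, so $3$ divides $\mu$ and $\nu$. Since $\hS$ is reduced of characteristic $3$, we may take cube roots and repeat. So every power of $3$ divides $\mu$ and $\nu$.

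Now let $n$ be prime to $3$, and choose a power $q$ of $3$ with $2n\mid q-1$. Adjoining $n$-th roots of $a$ and $1+a$ to $\mathbb F_q(a)$ gives a Kummer extension with group $(\Z/n)^2$. By Chebotarev's theorem, $S\otimes\mathbb F_q$ has a finite residue field $\kappa$ in which $1+a$ is an $n$-th power and $a$ generates $\kappa^\times/(\kappa^\times)^n\cong\Z/n$. As $-1$ is an $n$-th power in $\kappa$, we get $n\mid\mu$. Likewise $n\mid\nu$. Hence $\mu=\nu=0$.
\end{proof}

The group $\wh T$ has many finitely generated dense subgroups. The following lemma uses the additive structure of $\hS$ to single out $T$ among them.

\begin{lemma}\label{Lem::Torus}
Let $T'\leq\wh T$ be a finitely generated dense subgroup, and let $S'\subseteq\hS$ be the subring that it spans. Suppose that $B\subseteq\hS$ is a finitely generated $S'$-submodule whose inclusion induces an isomorphism $\wh B\to\hS$. Then $T'=T$, and $B=bS$ for some $b\in\hS^\times$.
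\end{lemma}
\begin{proof}
The map $\wh{S'}\to\hS$ is surjective because $T'$ is dense. The dense module $B$ is faithful over $S'$, so by flatness $\wh{S'}$ acts faithfully on $\wh B=\hS$. Hence the map is also injective, and we identify $\wh{S'}$ with $\hS$.

Let $\Omega$ be the module of K\"ahler differentials of $S'$ over $k$. Every derivation from $S'$ or $S$ to a finite module is continuous, so the completed modules of differentials of $S'$ and $S$ have the same universal property. Therefore
\[
\Omega\subseteq\wh\Omega=\hS\,da_1\oplus\dots\oplus\hS\,da_d.
\]
The continuous homomorphism $\wh T\to\wh\Omega$ given by $t\mapsto dt/t$ factors through the finite group $\wh T/\wh T^3$. So $T$ and $T'$ have the same image, and $da_i/a_i$ and $da_i/(1+a_i)$ lie in $\Omega$. The elements $da_i/a_i$ form a basis of $\wh\Omega$, and hence an $S'$-basis of $\Omega$. Expressing $da_i/(1+a_i)$ in this basis shows that $a_i/(1+a_i)\in S'$. Thus $1/(1+a_i)\in S'$ as well. Both elements are units of $\wh{S'}$ and so of $S'$. It follows that $S\subseteq S'$.

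Since $S$ is dense in $\wh{S'}$, the two natural maps $S'\to S'\otimes_SS'$ agree in every finite quotient of $S'\otimes_SS'$. This algebra is finitely generated, hence residually finite, so the two maps are equal. Thus each $s\in S'$ satisfies $s\otimes1=1\otimes s$ in $\hS\otimes_S\hS$, and $S'=S$. Now $T'$ is a dense subgroup of $\wh T\cap S^\times=T$, so $T'=T$. Finally, $B$ is a form of $S$.
\end{proof}

\subsection{Finitely Presented Metabelian Groups}
Let $Q$ be a finitely generated abelian group and $A$ a finitely generated $\Z Q$-module. Write $\Sigma^c(A)$ for the set of non-zero homomorphisms $v\colon Q\to\mathbb R$ such that $A$ is not finitely generated over the monoid $\{q:v(q)\geq0\}$. Clearly $\Sigma^c(A\oplus B)=\Sigma^c(A)\cup\Sigma^c(B)$.

\begin{theorem}[Bieri--Strebel \cite{BS}]\label{Thm::BS}
If some element of $\Z Q$ supported on $\{q:v(q)>0\}$ acts as the identity on $A$, then $v\notin\Sigma^c(A)$. If $\Sigma^c(A)$ contains no pair $v,-v$, then $A\rtimes Q$ is finitely presented.
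\end{theorem}

Let $\mathcal V$ be the set of non-zero homomorphisms $\nu\colon T\to\mathbb R$ such that, for every $i$, the minimum of $0,\nu(a_i),\nu(1+a_i)$ is attained at least twice. If the minimum and the maximum of three numbers are both attained twice, then the numbers are equal. Hence $\mathcal V\cap-\mathcal V=\emptyset$.

\begin{lemma}\label{Lem::Tame}
If $Q$ acts on a finitely generated $S$-module $A$ through an epimorphism $\chi\colon Q\to T$, then $\Sigma^c(A)\subseteq\{\nu\circ\chi:\nu\in\mathcal V\}$.
\end{lemma}
\begin{proof}
We use the first part of Theorem~\ref{Thm::BS}. If $v$ does not vanish on $\ker\chi$, take an element of $\ker\chi$ on which it is positive. If $v=\nu\circ\chi$ with $\nu\notin\mathcal V$, then for some $i$ one of the three terms in the relation $1+a_i-(1+a_i)=0$ has strictly smaller value than the others. Dividing by that term gives the required element.
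\end{proof}

\subsection{Fractran}
A \emph{Fractran program}, as introduced by Conway \cite{Con}, is a finite list of positive rational numbers. It defines a partial function $g$ on the positive integers by $g(n)=nf$, where $f$ is the first member of the list for which $nf$ is an integer. The program \emph{halts on $n$} if some iterate of $g$ is undefined at $n$.

\begin{theorem}[Endrullis--Grabmayer--Hendriks {\cite[Theorem 2.2]{EGH}}]\label{Thm::Fractran}
The set of Fractran programs that halt on every positive integer is $\Pi^0_2$-complete.
\end{theorem}

\section{Configurations and Their Groups}\label{Sec::Groups}

In this section we construct the groups used in both theorems. Fix subsets $J_1,\dots,J_m$ of $\{1,\dots,d\}$, and abbreviate $S_j=S_{J_j}$, $T_j=T_{J_j}$ and $\epsilon_j=\epsilon_{J_j}$. A \emph{configuration}
\[
\cC=(N;K_1,\dots,K_m)
\]
consists of a finitely generated $S$-module $N$ and, for each $j$, an $S_j$-submodule $K_j$ that is closed in $N$. An isomorphism of configurations is an isomorphism of $S$-modules that respects each $K_j$.

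Put $X=S\oplus N$ and $Y=S^m$, and form the group of matrices
\[
U=\begin{pmatrix}1&X&X&X\otimes_SY\\&1&S&Y\\&&1&Y\\&&&1\end{pmatrix}.
\]
We write $e_{il}(\cdot)$ for the elementary matrices in position $(i,l)$, and $U_{il}$ for the subgroup that they form. The decompositions of $X$ and $Y$ split each $U_{il}$ into summands, each a copy of $S$ or $N$, which we call \emph{root subgroups}. The $m+3$ root subgroups in $U_{12}$, $U_{23}$ and $U_{34}$ are called \emph{basic}. They generate $U$.

The group $Q=T\times T\times T_1\times\dots\times T_m$ acts on $U$, with $(t,t',t_1,\dots,t_m)$ acting as conjugation by $\diag(1,t,t',(t_j)_j)$. It acts on $U_{12}$, on $U_{23}$ and on the $j$-th summand of $U_{34}$ through the epimorphisms $Q\to T$ given by
\begin{equation}\label{Eq::Characters}
t^{-1},\qquad t/t',\qquad t'/t_j,
\end{equation}
and on the $j$-th summand of $U_{14}=X^m$ through $t_j^{-1}$.

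The group $D=\{\pm1\}^{m+3}$ also acts on $U$. It multiplies the basic root subgroups by independent signs, and each other root subgroup by the corresponding product of two or three signs. Thus $D$ acts on the root subgroups through pairwise distinct non-trivial characters, which we call their \emph{weights}. Define
\[
E=E(N)=U\rtimes(Q\times D),\qquad K=\bigoplus_{j=1}^m(S_j\oplus K_j)\leq\bigoplus_{j=1}^m(S\oplus N)=U_{14}.
\]
The subgroup $K$ is central in $U$ and normal in $E$. The group of the configuration is
\[
\Gamma(\cC)=E/K.
\]

\begin{proposition}\label{Prop::Group}
The group $\Gamma(\cC)$ is finitely generated, residually finite and solvable of derived length three. If each $K_j$ is finitely generated over $S_j$, then $\Gamma(\cC)$ is finitely presented. For fixed $d$ and $J_1,\dots,J_m$, a finite presentation can be computed from a presentation of $N$ and generators of the $K_j$.
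\end{proposition}

We prove this after two lemmas. Let $\ol U$ be the group of matrices obtained from $U$ by completing each entry.

\begin{lemma}\label{Lem::Completion}
We have $\wh E=\ol U\rtimes(\wh Q\times D)$ and $\wh{\Gamma(\cC)}=\wh E/\ol K$, where $\ol K=\bigoplus_j(\hS_j\oplus\ol{K_j})$.
\end{lemma}
\begin{proof}
For a finite-index ideal $I$ of $S$, let $U(I)$ be the kernel of reduction modulo $I$ on $U$. It is normal in $E$ and has finite index in $U$. Conversely, a finite-index normal subgroup of $E$ meets each basic root subgroup in a finite-index $S$-submodule, because $T$ spans $S$. Taking commutators, we see that it contains some $U(I)$. As $E$ splits over $U$, this gives the first formula, and the second follows.
\end{proof}

For Abels' groups over a commutative ring, finite presentability was characterised by Strebel, see \cite{San}. The next proof adapts the usual commutator calculation to our setting.

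\begin{lemma}\label{Lem::FP}
The group $E$ is finitely presented.
\end{lemma}
\begin{proof}
It suffices to treat $U\rtimes Q$. By Lemma~\ref{Lem::Tame}, the elements of $\Sigma^c(U_{12})$, $\Sigma^c(U_{13})$, $\Sigma^c(U_{23})$, $\Sigma^c(U_{24})$ and $\Sigma^c(U_{34})$ restrict to the first two factors of $Q$ as
\[
(-\nu,0),\quad(0,-\nu),\quad(\nu,-\nu),\quad(\nu,0),\quad(0,\nu)
\]
respectively, with $\nu\in\mathcal V$. Since $\mathcal V\cap-\mathcal V=\emptyset$, Theorem~\ref{Thm::BS} shows that $(A\times B)\rtimes Q$ is finitely presented for any two $A,B$ of these five modules, except possibly the pairs $\{U_{12},U_{24}\}$ and $\{U_{13},U_{34}\}$.

Let $H_1=U_{12}U_{23}U_{13}\rtimes Q$. The amalgam $H$ of $(U_{12}\times U_{13})\rtimes Q$ and $(U_{23}\times U_{13})\rtimes Q$ along $U_{13}\rtimes Q$ is finitely presented and maps onto $H_1$. The kernel meets the normal subgroup $U_{13}$ trivially, so it maps isomorphically onto the kernel of
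\[
H/U_{13}\to(U_{12}\times U_{23})\rtimes Q.
\]
It is therefore finitely generated as a normal subgroup, and $H_1$ is finitely presented. In the same way, so is $H_2=U_{23}U_{34}U_{24}\rtimes Q$.

Let $G$ be obtained from the amalgam of $H_1$ and $H_2$ along $U_{23}\rtimes Q$ by imposing $[U_{12},U_{34}]=1$ and $[U_{13},U_{24}]=1$. By the first paragraph, finitely many of these relations imply the rest, so $G$ is finitely presented. We claim that the natural epimorphism $G\to U\rtimes Q$ is injective.

In $G$, put $z(x,y)=[e_{13}(x),e_{34}(y)]$. Conjugating the relation $[e_{23}(s),e_{34}(y)]=e_{24}(sy)$ by $e_{12}(x)$ gives
\[
e_{12}(x)e_{24}(sy)e_{12}(-x)=[e_{13}(xs)e_{23}(s),e_{34}(y)]=e_{24}(sy)\,z(xs,y).
\]
Hence $z(xs,y)=[e_{24}(-sy),e_{12}(x)]=z(x,sy)$. So $z(x,y)$ lies in both $\langle U_{12},U_{24}\rangle$ and $\langle U_{13},U_{34}\rangle$. These two subgroups commute with each other, so both centralise $z(x,y)$. Conjugation by $e_{23}(s)$ sends $z(x,y)$ to $[e_{13}(x),e_{24}(sy)e_{34}(y)]=z(x,y)$. It follows that $z$ is bi-additive and defines a homomorphism from $X\otimes_SY$, whose image $Z$ commutes with all five subgroups. The commutator relations now give $G=U_{12}U_{23}U_{34}U_{13}U_{24}ZQ$. A product of this shape is trivial in $U\rtimes Q$ only if every factor is trivial, which proves the claim.
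\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop::Group}]
Since all weights are non-trivial, $[E,E]=U$. Moreover, $[U,U]=U_{13}U_{24}U_{14}$ is abelian and is not contained in $K$. So the derived length is three. Each $K_j$ is closed, so $E\cap\ol K=K$ and $\Gamma(\cC)$ is residually finite. It is finitely generated by Lemma~\ref{Lem::FP}. Since $T_j$ spans $S_j$, generators of the $S_j$-modules $S_j\oplus K_j$ generate $K$ as a normal subgroup. This gives finite presentability.

For the last assertion, note that the first row of $U$ is abelian. Hence $E(S^r)=V^r\rtimes E(0)$ for a fixed cyclic $E(0)$-module $V$. Fix once and for all a finite presentation of $E(S^2)$ on generators of $E(0)$ together with the basis $x_1,x_2$ of $S^2\leq U_{12}$. For $r\geq2$, imposing its relations on every pair from $x_1,\dots,x_r$ gives a presentation of $E(S^r)$. If $N$ is a quotient of $S^r$, then $E(N)$ is obtained by killing the relators of $N$ in $U_{12}$. Finally, each generator of $K$ is an explicit commutator $[[e_{12}(x),e_{23}(1)],e_{34}(y)]$.
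\end{proof}

\section{Computing the Genus}\label{Sec::Genus}

We now reduce the genus of $\Gamma(\cC)$ to a question about modules. A \emph{form of $\cC$} is a form $N'$ of $N$ such that $K_j'=N'\cap\ol{K_j}$ is dense in $\ol{K_j}$ for every $j$. We regard it as the configuration $\cC'=(N';K_1',\dots,K_m')$.

\begin{proposition}\label{Prop::Genus}
A finitely generated residually finite group has the same profinite completion as $\Gamma(\cC)$ if and only if it is isomorphic to $\Gamma(\cC')$ for some form $\cC'$ of $\cC$.
\end{proposition}

The groups $\Gamma(\cC')$ lie in the genus by Lemma~\ref{Lem::Completion} and Proposition~\ref{Prop::Group}. For the converse, write $\Gamma=\Gamma(\cC)$, and let $\Delta$ be any group in its genus. We regard $\Delta$ as a subgroup of $\hG=\wh\Delta$. Write
\[
\hG=P\rtimes(\wh Q\times D),\qquad P=\ol U/\ol K.
\]
The group $P$ is the closure of the derived subgroup of $\hG$. It is a nilpotent pro-$3$ group of finite exponent, and in particular it is locally finite. Let $P_\psi\leq P$ be the image of the completed root subgroup of weight $\psi$. The only characters of $D$ that vanish on $\ker\psi$ are $1$ and $\psi$, so inspecting matrix entries gives
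\begin{equation}\label{Eq::Centralisers}
C_P(D)=1,\qquad C_P(\ker\psi)=P_\psi.
\end{equation}
Put $V=[\Delta,\Delta]$, which is dense in $P$.

\begin{lemma}\label{Lem::Split}
After conjugating $\Delta$ in $\hG$, we have $\Delta=V\rtimes(Q'\times D)$ for a finitely generated dense subgroup $Q'\leq\wh Q$.
\end{lemma}
\begin{proof}
The finitely generated abelian group $\Delta/V$ has completion $\wh Q\times D$. So it embeds in this group and contains the torsion subgroup $D$. Hence $V=\Delta\cap P$ and $\Delta/V=Q'\times D$, with $Q'$ as in the statement.

The preimage of $D$ in $\Delta$ is locally finite. It therefore has a finite subgroup mapping onto $D$, and a Sylow $2$-subgroup of the latter maps isomorphically onto $D$. By Sylow's theorem in the profinite group $P\rtimes D$, we may conjugate $\Delta$ so that $D\leq\Delta$. For $\delta\in\Delta$, the groups $D$ and $\delta D\delta^{-1}$ are Sylow $2$-subgroups of a finite subgroup of $VD$, so they are conjugate under $V$. Thus $\Delta=VN_\Delta(D)$. By \eqref{Eq::Centralisers}, the normaliser of $D$ in $\hG$ is $\wh Q\times D$, and hence $N_\Delta(D)=Q'\times D$.
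\end{proof}

\begin{lemma}\label{Lem::Roots}
We have $Q'=Q$. The subgroups $V_\psi=V\cap P_\psi$ with $\psi$ basic generate $V$, and each is a form of the corresponding root subgroup.
\end{lemma}
\begin{proof}
The metabelian group $\Delta/[V,V]=V^{\mathrm{ab}}\rtimes(Q'\times D)$ is residually finite \cite{Hal59}, and its profinite completion is
\[
\hG/\ol{[P,P]}=\Big(\bigoplus_{\psi\text{ basic}}P_\psi\Big)\rtimes(\wh Q\times D).
\]
So $V^{\mathrm{ab}}$ embeds in $\bigoplus P_\psi$. It is a finitely generated module for $Q'\times D$, and since the extension splits, $\bigoplus P_\psi$ is its completion as a module. Decomposing into $D$-eigenspaces gives $V^{\mathrm{ab}}=\bigoplus B_\psi$, where $B_\psi\leq P_\psi$ is a finitely generated $k[Q']$-module with completion $P_\psi$.

Let $v\in V$ lift an element of $B_\psi$. The $D$-conjugates of $v$ generate a finite $3$-group. Fixed points lift under coprime action, so we can choose $v$ to be centralised by $\ker\psi$. Then $v\in P_\psi$ by \eqref{Eq::Centralisers}. Hence $B_\psi=V_\psi$. These subgroups generate $V^{\mathrm{ab}}$, and therefore generate the nilpotent group $V$.

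Apply Lemma~\ref{Lem::Torus} to each of the $m+2$ basic root subgroups other than $N$. It shows that every character in \eqref{Eq::Characters} maps $Q'$ into $T$. So every $(t,t',t_1,\dots,t_m)\in Q'$ has $t,t'\in T$ and $t_j\in T\cap\wh T_j=T_j$. Thus $Q'\leq Q$, and equality holds by density. Each $V_\psi$ is now a finitely generated $S$-module with completion $P_\psi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop::Genus}]
For $b,b'\in\hS^\times$ and $\beta_j\in\hS_j^\times$, conjugation by $\diag(1,b,b',(\beta_j)_j)$ is a continuous automorphism of $\wh E$ which fixes $\wh Q\times D$ and preserves $\ol K$. We may replace $\Delta$ by its image under any such \emph{diagonal automorphism}. By Lemma~\ref{Lem::Roots} and a suitable choice of $b,b'$, we may then assume that $\Delta$ is the image of the subgroup $E'\leq\wh E$ generated by $Q\times D$ and
\[
S\oplus N'\leq\ol{U_{12}},\qquad S\leq\ol{U_{23}},\qquad b_1S\oplus\dots\oplus b_mS\leq\ol{U_{34}},
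\]
where $N'$ is a form of $N$ and $b_j\in\hS^\times$.

The group $E'$ is the image of $E(N')\leq\wh E$ under the automorphism of $\wh E$ that multiplies the $j$-th part of the last column by $b_j$. By Lemma~\ref{Lem::Completion}, the inclusion of $E'$ therefore induces an isomorphism $\wh{E'}\to\wh E$. Also
\[
E'\cap\ol{U_{14}}=\bigoplus_j\,(b_jS\oplus b_jN').
\]
Since $\Delta=E'/(E'\cap\ol K)$, the kernel of $\wh E\to\wh\Delta$ is the closure of $E'\cap\ol K$. As $\wh\Delta=\hG$, this closure is $\ol K$. In other words, for every $j$,
\[
b_jS\cap\hS_j\text{ is dense in }\hS_j,\qquad b_jN'\cap\ol{K_j}\text{ is dense in }\ol{K_j}.
\]
The first condition and Lemma~\ref{Lem::Scalar} give $b_j\in\hS_j^\times S^\times$. After a further diagonal automorphism we may assume that $b_j=1$ for all $j$. The second condition then says that $N'$ defines a form $\cC'$ of $\cC$, and $\Delta=E(N')/\bigoplus_j(S_j\oplus K_j')=\Gamma(\cC')$.
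\end{proof}

\section{The Proof of Theorem~\ref{Thm::A}}\label{Sec::A}

In this section we take $d=4$ and $m=3$, with $J_1=\{1,3\}$, $J_2=\{2,4\}$ and $J_3=\emptyset$. We first show that rigidity can detect whether a module is the sum of two given subspaces, and then encode Fractran programs in that question.

Let $M\neq0$ be an $S$-module that is finitely generated over both $S_1$ and $S_2$. In particular, $M$ is a torsion $S$-module. For $j=1,2$, let $L_j\leq M$ be an $S_j$-submodule. Then $L_j=\bigcap_I(L_j+IM)$, where $I$ runs through the finite-index ideals of $S_j$. Each $IM$ is a finite-index $S$-submodule, so $L_j$ is closed in $M$. Choose a finite subspace $K_3$ that generates $M$ over $S$. For $w\in M$, define the configuration
\[
\cC_w=\big(N=Sx\oplus M;\ \ K_1=S_1x\oplus L_1,\ \ K_2=S_2(x+w)\oplus L_2,\ \ K_3\big),
\]
where $Sx$ is free of rank one. Each group $\Gamma(\cC_w)$ is finitely presented by Proposition~\ref{Prop::Group}.

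\begin{proposition}\label{Prop::Sum}
Suppose that $L_1+L_2$ is dense in $M$. Then the genus of $\Gamma(\cC_0)$ consists of the groups $\Gamma(\cC_w)$ with $w\in M$, and $\Gamma(\cC_w)\cong\Gamma(\cC_0)$ if and only if $w\in L_1+L_2$. In particular, $\Gamma(\cC_0)$ is profinitely rigid if and only if $L_1+L_2=M$.
\end{proposition}

This follows from Proposition~\ref{Prop::Genus} and the next two lemmas.

\begin{lemma}
If $L_1+L_2$ is dense in $M$, then the forms of $\cC_0$ are, up to isomorphism, exactly the configurations $\cC_w$.
\end{lemma}
\begin{proof}
Let $N'$ be a form of $\cC_0$. It contains the finite set $K_3$, and hence contains $M$. So $N'/M$ is a form of $Sx$, and $N'=S(bx+u)\oplus M$ for some $b\in\hS^\times$ and $u\in\wh M$.

For $j=1,2$ we have $\ol{K_j}=\hS_jx\oplus\ol{L_j}$. Projecting $N'\cap\ol{K_j}$ to the $x$-coordinate shows that $bS\cap\hS_j$ is dense in $\hS_j$. By Lemma~\ref{Lem::Scalar}, $b=\beta_1s_1=\beta_2s_2$ with $\beta_j\in\hS_j^\times$ and $s_j\in S^\times$. Applying $\epsilon_1$, which maps $\hS_2$ to $k$, gives $\beta_1\in S^\times$. So we may assume that $b=1$.

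The $x$-coordinates of the elements of $N'\cap\ol{K_j}$ now form a dense ideal of $S_j$, which must contain $1$. Thus $u+y_j\in\ol{L_j}$ for some $y_j\in M$. Since $L_j$ is closed, it follows that
\begin{equation}\label{Eq::Intersection}
N'\cap\ol{K_j}=S_j(x+u+y_j)\oplus L_j.
\end{equation}
Taking $x+u+y_1$ as the free generator identifies this form with $\cC_{y_2-y_1}$.

Conversely, let $w\in M$. By density and compactness, $\wh M=\ol{L_1}+\ol{L_2}$. So there is $u\in\ol{L_1}$ with $u+w\in\ol{L_2}$. The module $N'=S(x+u)\oplus M$ satisfies \eqref{Eq::Intersection} with $y_1=0$ and $y_2=w$. It is therefore a form of $\cC_0$ isomorphic to $\cC_w$.
\end{proof}

\begin{lemma}
We have $\Gamma(\cC_w)\cong\Gamma(\cC_0)$ if and only if $w\in L_1+L_2$.
\end{lemma}
\begin{proof}
If $w=l_1+l_2$ with $l_j\in L_j$, then the map that sends $x$ to $x+l_1$ and fixes $M$ is an isomorphism $\cC_0\to\cC_w$.

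Conversely, let $f\colon\Gamma(\cC_0)\to\Gamma(\cC_w)$ be an isomorphism. Since $Q$ is torsion-free, $f(D)$ lies in the locally finite group $(U/K)\rtimes D$. By Sylow's theorem we may assume that $f(D)=D$. Then $f$ preserves the centraliser $Q\times D$ of $D$. By \eqref{Eq::Centralisers}, it permutes the non-trivial images of the root subgroups. It permutes the basic ones, as these are the ones not contained in the second derived subgroup.

Among the basic root subgroups, $N$ is the only one that is not a cyclic module for $Q\times D$. Next, $U_{23}$ is the only one that does not commute with $N$. Finally, as $K_j\neq N$ for all $j$, the three summands of $U_{34}$ are the ones that do not commute with $[N,U_{23}]$. So $f$ preserves $N$ and $U_{23}$ and permutes the summands of $U_{34}$. It carries module generators to module generators. On $N$ it is semilinear with respect to an automorphism of $S$, and hence preserves the torsion submodule $M$. Thus $f(x)=s(x+y)$ for some $s\in S^\times$ and $y\in M$.

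Let $1_j$ be the $j$-th basis vector of $Y$. In $\Gamma(\cC_0)$ we have
\[
[[e_{12}(x),e_{23}(1)],e_{34}(1_j)]=1\qquad(j=1,2).
\]
Applying $f$, we find two indices $j$ for which the subspace $K_j$ of $\cC_w$ contains $s_j(x+y)$ for some $s_j\in S^\times$. As $K_3\leq M$, these indices are $1$ and $2$. The $x$-coordinate shows that $s_j\in S_j\cap S^\times=S_j^\times$, so $x+y\in K_1\cap K_2$. This means that $y\in L_1$ and $y-w\in L_2$, whence $w\in L_1+L_2$.
\end{proof}

We turn to the encoding. A \emph{rule system} consists of a positive integer $\ell$, finite sets $\mathcal R$ and $\mathcal H$ of positive integers, and positive integers $b_r,e_r$ for $r\in\mathcal R$. Its \emph{space} $W$ is the $k$-vector space with generators $[n]$ for $n\geq1$ and relations
\[
[r+\ell i]=[b_r+e_ri],\qquad[h+\ell i]=0\qquad(r\in\mathcal R,\ h\in\mathcal H,\ i\geq0).
\]

\begin{lemma}\label{Lem::Rules}
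From a rule system one can construct a $k[y,z]$-module $B$, free of finite rank over both $k[y]$ and $k[z]$, together with a $k[y]$-submodule $B_1$, a $k[z]$-submodule $B_2$ and an element $\beta\neq0$, such that $[n]\mapsto z^{n-1}\beta$ induces an isomorphism $W\cong B/(B_1+B_2)$.
\end{lemma}
\begin{proof}
Let $B$ be the free $k[z]$-module on $\beta$ and $\beta_r$ for $r\in\mathcal R$, and set $y\beta=z^\ell\beta$ and $y\beta_r=z^{e_r}\beta_r$. Let $B_2$ be generated over $k[z]$ by the elements $\beta-\beta_r$. Let $B_1$ be generated over $k[y]$ by the elements $z^{r-1}\beta-z^{b_r-1}\beta_r$ and $z^{h-1}\beta$. Then $B/B_2=k[z]\beta$, and the $y^i$-multiples of the generators of $B_1$ map to the defining relations of $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm::A}]
Take a Fractran program with partial function $g$, and let $\ell$ be a common denominator of its fractions. The fraction applied to $n$, if any, depends only on $n$ modulo $\ell$. For $1\leq r\leq\ell$, put $r$ in $\mathcal H$ if $g(r)$ is undefined. If $g(r)=rf$, put $r$ in $\mathcal R$ with $b_r=rf$ and $e_r=\ell f$. The relations of $W$ then say that $[n]=[g(n)]$ when $g(n)$ is defined, and that $[n]=0$ otherwise. If the program halts on every input, then $W=0$. If it does not, then the indicator function of the non-halting inputs defines a non-zero functional on $W$. Let $B,B_1,B_2$ be given by Lemma~\ref{Lem::Rules}.

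To ensure density we use a second, fixed rule system, with $\ell=2$, $\mathcal R=\{2\}$, $\mathcal H=\{3\}$ and $b_2=e_2=1$. Its space $W^*$ has relations $[2n]=[n]$ and $[2n+1]=0$ for $n\geq1$. So $W^*$ is one-dimensional, and its dual is spanned by the indicator function of the powers of $2$. Let $B^*,B_1^*,B_2^*,\beta^*$ be the corresponding data.

Let $(c_1,c_2)$ act on $B$ as $(y,z)$, and let $(c_3,c_4)$ act on $B^*$ as $(y,z)$. Using \eqref{Eq::Free}, define
\begin{align*}
M&=S\otimes_{k[c_1,\dots,c_4]}(B\otimes B^*)=F\otimes B\otimes B^*,\\
L_j&=F\otimes(B_j\otimes B^*+B\otimes B_j^*)\qquad(j=1,2),
\end{align*}
where unmarked tensor products are over $k$. The module $M$ is finitely generated over $k[c_1,c_3]$ and over $k[c_2,c_4]$, and hence over $S_1$ and over $S_2$. Since $a_iF\subseteq k[c_i]F$, each $L_j$ is an $S_j$-submodule. Moreover,
\[
M/(L_1+L_2)=F\otimes W\otimes W^*,
\]
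which vanishes if and only if the program halts on every input.

We claim that $L_1+L_2$ is always dense. Let $\phi$ be a continuous functional on $M$ that vanishes on $L_1+L_2$, and let $\xi\in F\otimes B$. The functional $\phi(\xi\otimes-)$ factors through $W^*$. So the sequence $n\mapsto\phi(c_4^{n-1}(\xi\otimes\beta^*))$ is a multiple of the indicator function of the powers of $2$. It is also eventually periodic, and hence zero. Thus $\phi=0$, as claimed.

By Proposition~\ref{Prop::Sum}, the group $\Gamma(\cC_0)$ is profinitely rigid if and only if the program halts on every input, and every group in its genus is finitely presented. The construction gives an explicit presentation of $M$ and explicit generators of $L_1$ and $L_2$. So Proposition~\ref{Prop::Group} computes a finite presentation of $\Gamma(\cC_0)$ from the program. Enumerating all Fractran programs and applying Theorem~\ref{Thm::Fractran} completes the proof.
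\end{proof}

\section{The Proof of Theorem~\ref{Thm::B}}\label{Sec::B}

In this section we take $d=1$, $m=3$ and $J_1=J_2=J_3=\emptyset$, and write $a=a_1$ and $c=c_1$. The module $N=Sx\oplus Sy$ is free of rank two, and $E=E(N)$ is the group in Theorem~\ref{Thm::B}. We express the branches of a tree by linear conditions, and then realise these conditions by a configuration.

Let $\cT$ be a tree and let $\cW$ be the set of finite binary words. For a word $s=0^{n_1}1\cdots0^{n_l}10^t$, put $\sigma(s)=(\lfloor n_1/2\rfloor,\dots,\lfloor n_l/2\rfloor)$. For $n\in\N$ and $s\in\cW$, define linear functionals of $v\in k^\cW$ by
\begin{align*}
\lambda_{0,s}(v)&=v_s-v_{s0}-v_{s1},\\
\lambda_{1,s}(v)&=v_s\ \text{ if }\sigma(s)\notin\cT,\text{ and $0$ otherwise},\\
\lambda_{n+2,s}(v)&=v_s\ \text{ if $s$ contains exactly $n$ ones, and $0$ otherwise}.
\end{align*}
Call $v$ \emph{admissible} if, for each $n\in\N$, we have $\lambda_{n,s}(v)=0$ for all but finitely many $s$.

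\begin{lemma}\label{Lem::Branches}
If $v$ is admissible and has infinite support, then $\cT$ has an infinite branch computable from $v$. If $\cT$ has an infinite branch, then there are $2^{\aleph_0}$ admissible vectors.
\end{lemma}
\begin{proof}
Choose a word $s$ with $v_s\neq0$ that is longer than every word $s'$ with $\lambda_{0,s'}(v)\neq0$ or $\lambda_{1,s'}(v)\neq0$. Then $v_{s0}\neq0$ or $v_{s1}\neq0$. Repeating this step extends $s$ to an infinite word $\omega$, all of whose long prefixes lie in the support of $v$. The conditions on the $\lambda_{n+2,s}$ force $\omega$ to contain infinitely many ones. The condition on $\lambda_{1,s}$ shows that $\sigma$ maps the prefixes of $\omega$ into $\cT$. They form the required branch.

Conversely, an infinite branch arises in this way from $2^{\aleph_0}$ infinite words $\omega$, because the parities of the $n_i$ are arbitrary. For each of them, the indicator function of the prefixes of $\omega$ is admissible.
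\end{proof}

By \eqref{Eq::Free}, we have $S=k[c]\oplus ak[c]\oplus a^2k[c]$, and the three projections are continuous. The first gives a continuous map $\hS\to k[[c]]$, which is multiplicative on $\ol{k[c]}$. For $u\in\hS$, let $u_i$ be the coefficient of $c^i$ in the image of $u$. Fix a computable bijection $\#\colon\cW\to\N$, and put
\[
p(s)=2^{3\#s},\qquad q(n)=2^{3n+1}.
\]
The numbers $p(s)+q(n)$ and $p(s)+q(n)+4$ are pairwise distinct, as their binary expansions show. Define continuous functionals on $\hS$ by
\[
\phi_{n,s}(u)=\lambda_{n,s}\big((u_{p(s')+q(n)})_{s'\in\cW}\big)+u_{p(s)+q(n)+4},
\]
and let $\Phi=(\phi_{n,s})\colon\hS\to k^{\N\times\cW}$. Each coefficient $u_i$ occurs in at most two of these functionals, and $\Phi$ sends the monomials $c^{p(s)+q(n)+4}$ to the standard basis vectors. So $\Phi(S)$ is the space of finitely supported families. Put
\[
A=\operatorname{span}\{c^{p(s)}:s\in\cW\},\qquad B=\operatorname{span}\{c^{q(n)}:n\in\N\},\qquad L=S\cap\ker\Phi.
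\]
These subspaces are closed in $S$. We define $\Gamma_\cT=\Gamma(\cC_\cT)$, where
\[
\cC_\cT=\big(N;\ \ K_1=ky,\ \ K_2=kx\oplus Ay,\ \ K_3=Bx\oplus Ly\big).
\]

\begin{lemma}\label{Lem::Kernel}
We have $\ol L=\ker\Phi$.
\end{lemma}
\begin{proof}
Let $\phi$ be a continuous functional that vanishes on $L$. On $S$ we have $\phi=\sum\gamma_{n,s}\phi_{n,s}$, where $\gamma_{n,s}=\phi(c^{p(s)+q(n)+4})$. Now $c^i\in L$ whenever $i$ has more than three non-zero binary digits, and this holds on arbitrarily long intervals. So the eventually periodic sequence $\phi(c^i)$ is eventually zero. The sum is therefore finite, and $\phi$ vanishes on $\ker\Phi$ by continuity.
\end{proof}

For $u\in\ol A$, put $v(u)=(u_{p(s)})_{s\in\cW}$. By compactness, every element of $k^\cW$ has this form. Multiplying power series gives
\begin{equation}\label{Eq::Product}
\phi_{n,s}(wu)=w_{q(n)}\,\lambda_{n,s}(v(u))\qquad(w\in B,\ u\in\ol A).
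\end{equation}
For an admissible vector $v$, put
\[
K_3^v=\{wx+ry: w\in B,\ r\in S,\ \phi_{n,s}(r)=-w_{q(n)}\lambda_{n,s}(v)\text{ for all }n,s\}.
\]

\begin{lemma}\label{Lem::TreeForms}
Up to isomorphism, the forms of $\cC_\cT$ are exactly the configurations $\cC^v=(N;K_1,K_2,K_3^v)$ with $v$ admissible. If $v$ has finite support, then $\cC^v\cong\cC_\cT$.
\end{lemma}
\begin{proof}
Let $N'$ be a form of $\cC_\cT$. By the density conditions for $K_1$ and $K_2$, it contains $y$ and some $x+uy$ with $u\in\ol A$. These elements generate a dense submodule, so $N'$ equals
\[
N_u=S(x+uy)\oplus Sy.
\]
Now let $u\in\ol A$ be arbitrary. The module $N_u$ is a form of $N$. It meets $\ol{K_1}$ and $\ol{K_2}$ in the dense subspaces $ky$ and $k(x+uy)\oplus Ay$. By Lemma~\ref{Lem::Kernel}, an element $w(x+uy)+ry$ of $N_u$ lies in $\ol{K_3}$ if and only if $w\in B$ and $\Phi(r)=-\Phi(wu)$. In particular, $N_u\cap\ol{K_3}$ contains $Ly$. So it is dense in $\ol{K_3}$ if and only if its projection
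\[
\{w\in B:\Phi(wu)\text{ has finite support}\}
\]
is dense in $\ol B$. By \eqref{Eq::Product}, this projection is spanned by those $c^{q(n)}$ for which $\lambda_{n,s}(v(u))=0$ for almost all $s$. Since the coefficient functionals are continuous, it is dense if and only if $v(u)$ is admissible.

In that case, the basis $x+uy,y$ identifies the form $N_u$ with $\cC^{v(u)}$. If $v$ has finite support, we may choose $u\in A$ with $v(u)=v$, and then $N_u=N$.
\end{proof}

The subspace $K_3^v$ determines $v$. Indeed, if $s$ contains exactly $n$ ones, then $K_3^v$ contains an element $c^{q(n+2)}x+ry$, and for any such element
\begin{equation}\label{Eq::Recover}
v_s=-\phi_{n+2,s}(r).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{Thm::B}]
By Proposition~\ref{Prop::Genus} and Lemma~\ref{Lem::TreeForms}, the genus of $\Gamma_\cT$ consists of the groups $\Gamma(\cC^v)$ with $v$ admissible. If $\cT$ has no infinite branch, then every such $v$ has finite support by Lemma~\ref{Lem::Branches}, and so $\Gamma_\cT$ is profinitely rigid. Otherwise there are $2^{\aleph_0}$ admissible vectors. By \eqref{Eq::Recover}, they give quotients of $E$ by pairwise distinct normal subgroups. A finitely generated group has only countably many homomorphisms to any given countable group, so these quotients fall into $2^{\aleph_0}$ isomorphism classes.

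Given a word in the generators of $E$, we can compute its matrix, and then decide whether it is trivial in $\Gamma_\cT$ using finitely many membership queries to $\cT$. Hence $\cT\mapsto\Gamma_\cT$ is continuous.

Residual finiteness, isomorphism and having the same finite quotients are Borel conditions on marked groups, since they quantify only over words and finite groups. So the set of profinitely rigid groups is coanalytic. Its preimage under $\cT\mapsto\Gamma_\cT$ is the set of trees with no infinite branch, which is complete coanalytic \cite[Theorem 27.1]{Kec}. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor::C}]
We have just seen that $\cT$ computes the word problem of $\Gamma_\cT$. Conversely, $\sigma$ is surjective, and $\sigma(s)\in\cT$ if and only if $c^{p(s)+q(1)}y\in K_3$. So the word problem has the same Turing degree as $\cT$. Trees consisting of sequences of length at most one occur in every degree and have no infinite branch. This proves (1).

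For (2), take Kleene's computable tree $\cT$, which has an infinite branch but no computable one. Then $\Gamma_\cT$ has solvable word problem and its genus has cardinality $2^{\aleph_0}$. Suppose that a member $\Gamma(\cC^v)$ of the genus is recursively presented. Then $K_3^v$ is recursively enumerable, so $v$ is computable by \eqref{Eq::Recover}. By Lemma~\ref{Lem::Branches}, the support of $v$ is finite, and hence $\Gamma(\cC^v)\cong\Gamma_\cT$.
\end{proof}

\begin{thebibliography}{BMRS20}

\bibitem[Abe79]{Abe} H. Abels, \emph{An example of a finitely presented solvable group}, in: Homological Group Theory, London Math. Soc. Lecture Note Ser. 36 (1979), 205--211.

\bibitem[Bau72]{Bau} G. Baumslag, \emph{A finitely presented metabelian group with a free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. 35 (1972), 61--62.

\bibitem[BS80]{BS} R. Bieri and R. Strebel, \emph{Valuations and finitely presented metabelian groups}, Proc. London Math. Soc. (3) 41 (1980), 439--464.

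\bibitem[Bla24]{Bla} G. Blachar, \emph{Profinite rigidity of lamplighter groups}, arXiv:2410.15945.

\bibitem[Bri11]{Bri} M. R. Bridson, \emph{Decision problems and profinite completions of groups}, J. Algebra 326 (2011), 59--73.

\bibitem[BMRS20]{BMRS} M. R. Bridson, D. B. McReynolds, A. W. Reid and R. Spitler, \emph{Absolute profinite rigidity and hyperbolic geometry}, Ann. of Math. (2) 192 (2020), 679--719.

\bibitem[BRS23]{BRS} M. R. Bridson, A. W. Reid and R. Spitler, \emph{Absolute profinite rigidity, direct products, and finite presentability}, arXiv:2312.06058.

\bibitem[BW14]{BW} M. R. Bridson and H. Wilton, \emph{The isomorphism problem for profinite completions of finitely presented, residually finite groups}, Groups Geom. Dyn. 8 (2014), 733--745.

\bibitem[Con87]{Con} J. H. Conway, \emph{FRACTRAN: a simple universal programming language for arithmetic}, in: Open Problems in Communication and Computation, Springer (1987), 4--26.

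\bibitem[EGH09]{EGH} J. Endrullis, C. Grabmayer and D. Hendriks, \emph{Complexity of Fractran and productivity}, in: Automated Deduction, CADE-22, Springer (2009); arXiv:0903.4366.

\bibitem[Hal54]{Hal54} P. Hall, \emph{Finiteness conditions for soluble groups}, Proc. London Math. Soc. (3) 4 (1954), 419--436.

\bibitem[Hal59]{Hal59} P. Hall, \emph{On the finiteness of certain soluble groups}, Proc. London Math. Soc. (3) 9 (1959), 595--622.

\bibitem[Kec95]{Kec} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Grad. Texts in Math. 156, Springer, 1995.

\bibitem[Kha81]{Kha} O. Kharlampovich, \emph{A finitely presented solvable group with unsolvable word problem}, Izv. Akad. Nauk SSSR Ser. Mat. 45 (1981), 852--873.

\bibitem[KMS17]{KMS} O. Kharlampovich, A. Myasnikov and M. Sapir, \emph{Algorithmically complex residually finite groups}, Bull. Math. Sci. 7 (2017), 309--352.

\bibitem[NS21]{NS} N. Nikolov and D. Segal, \emph{Constructing uncountably many groups with the same profinite completion}, New Zealand J. Math. 52 (2021), 765--771.

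\bibitem[NW25]{NW} N. Nikolov and J. Wykowski, \emph{The profinite rigidity of torsion-free lamplighter groups}, arXiv:2512.19295.

\bibitem[Pic74]{Pic} P. F. Pickel, \emph{Metabelian groups with the same finite quotients}, Bull. Austral. Math. Soc. 11 (1974), 115--120.

\bibitem[San19]{San} Y. Santos Rego, \emph{On the finiteness length of some soluble linear groups}, arXiv:1901.06704.

\bibitem[WW14]{WW} P. Wesolek and J. Williams, \emph{Chain conditions, elementary amenable groups, and descriptive set theory}, arXiv:1410.0975.

\bibitem[Wyk25a]{WykA} J. Wykowski, \emph{Profinite rigidity over Noetherian domains}, arXiv:2502.10278.

\bibitem[Wyk25b]{WykB} J. Wykowski, \emph{The profinite rigidity of free metabelian groups}, arXiv:2503.10321.

\end{thebibliography}

\end{document}
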